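# The base locus of the bicanonical system on surfaces with $K^2=4$

Claude

*Autonomous unpublished manuscript*

## Introduction

The aim of this paper is to determine the base scheme of the bicanonical system on complex surfaces of general type with $K^2=4$, the largest value of $K^2$ not covered by Reider's theorem. Our main result is

**Theorem 0.1.** *Let $X$ be a canonical surface with $K_X^2=4$. Then the base scheme of $|2K_X|$ is either empty or a single reduced point, and both cases occur. In particular, a general bicanonical curve on the minimal model of $X$ is smooth.*

The bicanonical system is free if $K^2\ge5$ ([Re]) or $p_g>0$ (see [MP, §3]). For $K^2=4$ and $p_g=0$, Weng [We] proved that no $(-2)$-curve lies in the base locus. Langer [La, Theorem 0.1] proved that the base locus is a finite set of smooth points of $X$. Theorem 0.1 replaces finiteness by the optimal bound.

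Catanese and Tovena [CT] and Kotschick [Ko] related base points to projective unitary representations of the fundamental group. As Langer pointed out, this criterion is hard to apply, because the group may be unknown or infinite. We show that only two small quotients of the group matter.

**Theorem 0.2.** *Let $S$ be a minimal surface of general type with $K_S^2=4$ and $p_g=0$. Up to conjugation there is at most one homomorphism $\pi_1(S)\to \mathrm{SO}(3)$ whose flat bundle has second Stiefel–Whitney class $w_2(S)$. It exists if and only if $|2K_S|$ has a base point, and its image is $\mathbb Z_2\oplus\mathbb Z_2$ or $A_4$.*

**Corollary 0.3.** *If $|2K_S|$ has a base point, then either the $2$-primary part of $\operatorname{Tors}S$ is $\mathbb Z_2\oplus\mathbb Z_2$, or $\operatorname{Tors}S$ has odd order divisible by $3$.*

To prove these results we pass to finite étale coverings $Y\to S$ with $K_Y=2L$. Each base point contributes to $h^1(L)$. A second base point, or a representation with infinite image, gives a covering on which $|L|$ maps onto a ruled surface, and the Galois group then leads to a contradiction. The comparison of $L^2$ with $h^0(L)$ is in the spirit of Konno's work on even surfaces [Kn].

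Section 5 shows that the bound cannot be lowered. The example given there has image $\mathbb Z_2\oplus\mathbb Z_2$. We do not know whether $A_4$ occurs.

## 1. Preliminaries

In Sections 1–4, $S$ is a minimal surface of general type with $K^2=4$ and $p_g=0$, where $K=K_S$. Thus $q(S)=0$, $\chi(\mathcal O_S)=1$, and $\operatorname{Tors}S$ is the character group of the finite group $H_1(S,\mathbb Z)$. We often use that $D(K-D)$ is even for every divisor $D$. Fibrations have connected fibres. We write $Q_8$, $2T$, $2O$, $2I$ for the preimages in $\mathrm{SU}(2)$ of the subgroups $\mathbb Z_2^2$, $A_4$, $S_4$, $A_5$ of $\mathrm{SO}(3)$.

We need the following known results.

**Theorem 1.1** ([La, Theorem 0.1]). *The system $|2K|$ has finitely many base points, and none of them lies on a $(-2)$-curve.*

**Theorem 1.2** ([Do]; see also [Kb, Chapters IV, V]). *A rank $2$ bundle with $c_1^2=4c_2$ which is stable for some ample divisor has a projectively flat Hermitian metric. A bundle with such a metric is semistable for every ample divisor.*

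**Theorem 1.3** (Xiao).

1. *$S$ has no fibration of genus $2$* ([X1]; see [MP, §2]).
2. *A relatively minimal fibration $f$ of genus $g\ge2$ satisfies $K_f^2\ge(4-4/g)\chi_f$* ([X2]).

**Theorem 1.4** ([BPS, Theorem 1.1]). *A minimal surface of general type with $K^2=4\chi$ and maximal Albanese dimension has $q=2$.*

**Theorem 1.5** ([Se, Theorem 5.3]). *There is a constant $J$ such that every finite group of birational transformations of $\mathbb P^2$ has a normal abelian subgroup of index at most $J$.*

The next lemma is classical.

**Lemma 1.6.** *Let $\Sigma\subset\mathbb P^r$ be an irreducible nondegenerate surface of degree $d$, and let $\gamma$ be the geometric genus of a general hyperplane section.*

1. *If $d\ge2r-3$, then the quadratic forms restrict to a space of dimension at least $4r-2$ on $\Sigma$.*
2. *If $d\le 2r-3$, then $\gamma\le d+1-r$ and $\Sigma$ is birationally ruled.*

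*Proof.* A general codimension $2$ linear section consists of $d$ points in general position in $\mathbb P^{r-2}$. They impose at least $\min(d,2r-3)$ conditions on quadrics. In case 1 the dimension is therefore at least $(r+1)+r+(2r-3)$.

In case 2, the bundle $\mathcal O(1)$ on the normalized hyperplane section $H$ has at least $r$ sections. It is nonspecial by Clifford's theorem, so $r\le d+1-\gamma$. On a resolution $\tilde\Sigma$ we get $K_{\tilde\Sigma}H=2\gamma-2-d<0$ with $H$ nef, Q.E.D.

## 2. Spin representations

Call a rank $2$ bundle $E$ on $S$ *special* if $\det E\simeq\mathcal O(K)$ and $E$ has a projectively flat Hermitian metric. Then $c_2(E)=1$. Proposition 2.2 below is essentially contained in [CT] and [Ko]; we prove it in the form we need.

**Lemma 2.1.** *If $D\ge0$, $KD\le2$ and $D(K-D)\le1$, then $D=0$.*

*Proof.* By parity $D^2\ge KD$. By the Hodge index theorem $D^2\le(KD)^2/4\le KD/2$. Hence $KD=D^2=0$, and so $D=0$, Q.E.D.

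**Proposition 2.2.** *A special bundle $E$ has $h^0(E)=h^1(E)=h^2(E)=1$ and sits in an exact sequence*
$$0\to\mathcal O\to E\to\mathcal I_x(K)\to0.\tag{1}$$
*The map $E\mapsto x$ is a bijection from the isomorphism classes of special bundles to the base points of $|2K|$.*

*Proof.* We have $H^1(2K)=0$. So $\operatorname{Ext}^1(\mathcal I_x(K),\mathcal O)=H^1(\mathcal I_x(2K))^*$ has dimension $1$ if $x$ is a base point, and is zero otherwise.

Let $E$ be special. Then $\chi(E)=1$ and $h^0(E)=h^2(E)$, so $E$ has a nonzero section. Let $D$ be the divisorial part of its zero scheme. Then $D(K-D)\le c_2(E)=1$. Also $KD\le2$, since $E$ is $K$-semistable by continuity. Thus $D=0$, and we get a nonsplit sequence (1). It gives $h^0(E)=1$, hence $h^1(E)=1$.

Conversely, a base point $x$ gives a locally free extension (1). A saturated line subsheaf other than $\mathcal O$ has the form $\mathcal O(K-D)$, where $D\ge 0$ passes through $x$ and $D(K-D)\le1$. By Lemma 2.1, $KD\ge3$. Take $H=H_0+mK$ with $H_0$ ample and $2m>KH_0$. Then $DH\ge3m>KH/2$, so $E$ is $H$-stable. By Theorem 1.2 it is special, Q.E.D.

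**2.3.** Assume from now on that a special bundle $E$ exists. Its pull-back to the universal covering $U$ of $S$ is $\Lambda\otimes\mathbb C^2$, where $\Lambda^{2}\simeq K_U$. Since $U$ is simply connected, this square root of $K_U$ is unique up to isomorphism.

Let $\Pi$ be the group of those lifts of deck transformations to $\Lambda$ which induce the natural action on $K_U$. It is a central extension of $\pi_1(S)$ by $\{1,z\}$. A unitary representation $\sigma$ of $\Pi$ is called *spin* if $\sigma(z)=-1$. It defines a projectively flat bundle
$$E_\sigma=(\Lambda\otimes\sigma)/\Pi,\qquad \operatorname{ch}E_\sigma=\dim\sigma\cdot e^{K/2},\qquad E_\sigma^*(K)=E_{\sigma^*}.$$

The special bundles are exactly the bundles $E_\rho$ for spin representations $\rho\colon\Pi\to\mathrm{SU}(2)$. Holomorphic sections of unitary flat bundles are parallel, so $E_\rho$ determines $\rho$. Hence *the base points of $|2K|$ correspond bijectively to the conjugacy classes of spin representations $\rho\colon\Pi\to\mathrm{SU}(2)$.* The letter $\rho$ always denotes such a representation.

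Riemann–Roch gives $\chi(E_\sigma)=\frac12\dim\sigma$. So $\dim\sigma$ is even, and every $\rho$ is irreducible. Together with Serre duality it gives
$$\sigma\simeq\sigma^*\ \text{ and }\ \dim\sigma\equiv2\pmod 4\quad\Longrightarrow\quad h^1(E_\sigma)\text{ is odd}.\tag{2}$$

**Proposition 2.4.** *Suppose that the image of $\rho$ normalizes a maximal torus $T\subset\mathrm{SU}(2)$. Let $\pi\colon S'\to S$ be the étale double covering defined by $\Pi'=\rho^{-1}(T)$. Then $q(S')=0$, the image of $\rho$ is conjugate to $Q_8$, and $|2K|$ has only one base point.*

*Proof.* Write $\rho=\operatorname{Ind}_{\Pi'}^{\Pi}\lambda$. Let $\mu$ run through the identity component of $\operatorname{Hom}(\pi_1(S'),\mathrm U(1))$. The determinant of $\operatorname{Ind}(\lambda\mu)$ varies continuously in a finite group, so it is trivial. If $q(S')>0$, we obtain infinitely many base points, contrary to Theorem 1.1. Hence $q(S')=0$ and $p_g(S')=1$.

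Let $\iota$ be the covering involution. For odd $k$, let $N_k$ be the line bundle on $S'$ attached to $\lambda^k$. Then
$$\iota^*N_k=N_{-k},\qquad N_k+N_{-k}\sim K_{S'},\qquad N_k\equiv\tfrac12K_{S'},\qquad N_k^2=2.$$
Both $\operatorname{Ind}\lambda$ and $\operatorname{Ind}\lambda^3$ are spin with trivial determinant. By Proposition 2.2 their sections give curves $A\in|N_1|$ and $A'\in|N_3|$. The curves $A,\iota A$ have no common component, and neither do $A',\iota A'$.

Since $p_g(S')=1$, we have $A+\iota A=A'+\iota A'$. Therefore $A=P+R$ and $A'=P+\iota R$ with $P,R\ge0$. Now
$$\iota R-R\sim N_3-N_1\sim A-\iota A.$$
So the class of $A+R$ is $\iota$-invariant, and $A+R\sim\pi^*B$ for some $B$. Then $2B(K-B)=(A+R)(A-R)=2-R^2$, which gives $R^2\equiv2\pmod 4$.

On the other hand, $R\equiv\iota R$ and $P\equiv\iota P$. So $P^2=P\cdot\iota P$, $PR=P\cdot\iota R$ and $R^2=R\cdot\iota R$ are nonnegative. From $P^2+2PR+R^2=2$ we get $R^2=2$ and $P^2=PA=0$. By the Hodge index theorem $P=0$. Hence $N_3\simeq N_{-1}$, that is, $\lambda^4=1$, and the image is $Q_8$.

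The $Q_8$-invariant forms $\xi^2\eta^2$ and $\xi^4+\eta^4$ have no common zero on $\mathbb P^1$. Evaluate them on the section of $E_\rho$. This gives two sections of $2K$ whose only common zero is the zero of that section, Q.E.D.

## 3. Even coverings

**3.1.** Let $\tilde G$ be a finite quotient of $\Pi$ in which $z\ne1$. Put $G=\tilde G/\langle z\rangle$ and $n=|G|$. We obtain an étale $G$-covering $Y\to S$ and a $\tilde G$-linearized line bundle $L$ on $Y$ with
$$K_Y=2L,\qquad L^2=\chi(\mathcal O_Y)=n,\qquad\chi(L)=n/2.$$
We have $H^i(L)=\bigoplus\sigma^*\otimes H^i(E_\sigma)$, where $\sigma$ runs over the irreducible spin representations of $\tilde G$. Put $h=h^1(L)$ and $r=h^0(L)-1$. Since $h^0(L)=h^2(L)$, we get
$$h=\sum_\sigma\dim\sigma\cdot h^1(E_\sigma),\qquad n=4r+4-2h.\tag{3}$$

**Lemma 3.2.** *Let $f\colon Y\to B$ be a $G$-equivariant fibration of genus $g$ over a curve of genus $b$. Let $G_0$ be the kernel of the action of $G$ on $B$.*

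1. *$G_0$ acts nontrivially on $\mathbb P(\sigma)$ for every spin representation $\sigma$ of $\tilde G$.*
2. *$g-1\ge2|G_0|\ge4$ and $n\ge(g^2-1)(b-1)$.*
3. *If some $\rho$ with image $2T$, $2O$ or $2I$ factors through $\tilde G$, then $4$ divides $|G_0|$ and $n\ge80(b-1)$.*

*Proof.* 1. Otherwise $(B\times\mathbb P(\sigma))/G$ is, generically over $B/G$, a Severi–Brauer variety. By Tsen's theorem there is an equivariant morphism $B\to\mathbb P(\sigma)$. The tautological bundle pulls back to a $\tilde G$-stable line bundle $M\subset\mathcal O_Y\otimes\sigma$ with $M^2=0$. Since $z$ acts trivially on $L+M$, this bundle descends to a line bundle $A$ on $S$. Then
$$nA(K-A)=(L+M)(L-M)=n.$$
So $A(K-A)=1$, which is impossible.

2. If $F$ is a general fibre of $f$, then its étale quotient $F/G_0$ is a general fibre of $S\to B/G$. It has genus at least $3$ by Theorem 1.3, and $G_0\ne1$ by part 1. This gives the first inequality. Put $t=(g-1)(b-1)$. The slope inequality reads $4n-8t\ge(4-4/g)(n-t)$, that is, $n\ge(g+1)t$.

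3. By part 1, $G_0$ maps onto a nontrivial normal subgroup of $A_4$, $S_4$ or $A_5$. Such a subgroup has order divisible by $4$. Hence $g\ge9$, Q.E.D.

**Lemma 3.3.** *Assume that $n\ge10$, $h\ge4$, and that $b<h/2$ for every $G$-equivariant fibration of $Y$. Then the image $\Sigma\subset\mathbb P^r$ of $\varphi_L$ is a birationally ruled surface of degree $d\le2r-4$.*

*Proof.* By (3), $r>n/4$. Suppose that $|L|$ is composed with an irreducible pencil $\{F\}$. Then $LF\le n/r<4$, and $F^2\le9/n<1$ by the Hodge index theorem. So the pencil is an equivariant fibration with $g-1=LF\le3$, contrary to Lemma 3.2. Thus $\Sigma$ is a surface.

If $q(Y)\ge3$, then by Theorem 1.4 the Albanese map is an equivariant fibration with $b=q(Y)$. So in all cases $q(Y)<2h-5$. By (3),
$$h^0(2L)=p_g(Y)=4r+3-2h+q(Y)<4r-2.$$
Now apply Lemma 1.6, Q.E.D.

If $\Sigma$ is not rational, its ruling has a base $B_0$ of genus $b_0\ge1$, and $G$ acts on $B_0$. The Stein factorization of $Y\to B_0$ is then an equivariant fibration with $b\ge b_0$.

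**Proposition 3.4.** *Every spin representation $\rho\colon\Pi\to\mathrm{SU}(2)$ has finite image.*

*Proof.* Otherwise the image $\Gamma$ is dense, by Proposition 2.4. Choose $\alpha,\beta\in\Gamma$ such that
$$c=\operatorname{tr}[\alpha^{60},\beta^{60}]-2\ne0.$$
Let $R\subset\mathbb C$ be the ring generated by $\sqrt{-1}$, $1/c$ and the matrix entries of the elements of $\Gamma$. It is finitely generated, so it admits a homomorphism to a number field. Taking completely split primes, we get homomorphisms $R\to\mathbb F_p$ for arbitrarily large $p$. Such $p$ satisfy $p\equiv1\pmod4$.

By Dickson's theorem, a proper subgroup of $\mathrm{SL}_2(\mathbb F_p)$ is triangular or monomial over $\overline{\mathbb F}_p$, or has projective image $A_4$, $S_4$ or $A_5$. In each case a commutator of two $60$-th powers has trace $2$. Hence $\Pi$ maps onto $\tilde G=\mathrm{SL}_2(\mathbb F_p)$, with $z\mapsto-1$. We apply 3.1 to this quotient.

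A faithful character of $\mathbb F_p^*$ induces, from the Borel subgroup, an irreducible self-dual spin representation of dimension $p+1\equiv2\pmod4$ (see [FH, §5.2]). By (2) and (3), $h\ge p+1$.

The group $G=\mathrm{PSL}_2(\mathbb F_p)$ is simple. By Lemma 3.2, every equivariant fibration has $G_0=G$, and hence $b=0$, since $q(S)=0$. By Lemma 3.3 and the remark after it, $\Sigma$ is a rational surface.

The perfect group $\tilde G$ cannot act on $H^0(L)$ by scalars, because $z$ acts as $-1$. So $G$ acts faithfully on $\Sigma$. For large $p$ this contradicts Theorem 1.5, Q.E.D.

**Proposition 3.5.** *Suppose that two nonconjugate spin representations $\rho_1,\rho_2\colon\Pi\to\mathrm{SU}(2)$ factor through $\tilde G$, and that $\rho_1$ has image $2T$, $2O$ or $2I$. Then $n\ge40(h-2)$.*

*Proof.* We have $n\ge12$, and $h\ge4$ by (3). Assume that $n<40(h-2)$. By Lemma 3.2, every equivariant fibration has $b<h/2$, so Lemma 3.3 applies.

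The common zeros of the sections in $\rho_j^*\otimes H^0(E_{\rho_j})\subset H^0(L)$ lie over the base point attached to $\rho_j$. These two points are distinct, so $|L|$ is free. Let $\delta=\deg\varphi_L$. Then $\delta d=n\le4r-4$ and $d\ge r-1$. Hence $\delta\le4$, and if $\delta=4$ then $\Sigma$ has minimal degree and is rational.

The morphism $\varphi_L$ induces a finite morphism from the canonical model of $Y$ to the normalization $\Sigma^\nu$. The group $G$ acts freely on this canonical model. If $\alpha\in G$ fixes a point of $\Sigma^\nu$, then $\langle\alpha\rangle$ acts freely on the fibre over it and preserves the local degrees. These add up to $\delta$, so *the order of $\alpha$ divides $\delta$.*

If $\Sigma$ is rational, every $\alpha$ has a fixed point, by the holomorphic Lefschetz formula on an equivariant resolution. Since $G$ has elements of orders $2$ and $3$, we get $6\mid\delta$, a contradiction.

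So $\Sigma$ is ruled over a curve $B_0$ of genus $b_0\ge1$, and $\delta\le3$. For the resulting fibration of $Y$, the group $G_0$ contains an involution, by Lemma 3.2. This involution preserves the rational curves of the ruling, so it has fixed points on $\Sigma^\nu$. Therefore $\delta=2$ and $d=n/2$.

Let $\iota$ be the involution of $Y$ defined by $\varphi_L$; it is biregular because $Y$ is minimal. A general $C\in|L|$ is smooth with $2g(C)-2=3n$. The curve $C/\iota$ is the normalization of a general hyperplane section of $\Sigma$. By Lemma 1.6 and (3), its genus $\gamma$ satisfies
$$2\gamma-2\le 2d-2r=\tfrac n2+2-h.\tag{4}$$
In particular $C\to C/\iota$ is ramified, so the fixed curve $R$ of $\iota$ is nonzero.

The bundle $K_Y\simeq\varphi_L^*\mathcal O(2)$ has an $\iota$-linearization which is trivial at all fixed points. The natural linearization differs from it by a constant sign. It acts as $-1$ along $R$, and would act as $+1$ at an isolated fixed point. So there are no isolated fixed points, and $Y/\iota$ is smooth.

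The double covering formula gives $n=2(1-b_0)+\frac14K_YR$, so $LR=2n+4(b_0-1)$. The Hurwitz formula $3n=2(2\gamma-2)+LR$ now gives
$$2\gamma-2=\tfrac n2+2-2b_0.$$
By (4), $b_0\ge h/2$. This contradicts $b_0\le b<h/2$, Q.E.D.

## 4. Proof of Theorems 0.1 and 0.2

For $p_g>0$ the bicanonical system is free. So let $S$ be as above, and assume that $|2K|$ has a base point. By Theorem 1.1 the base schemes on $S$ and on its canonical model agree. By Propositions 2.4 and 3.4, each $\rho$ has image $Q_8$, $2T$, $2O$ or $2I$, and in the first case the base point is unique.

**4.1. The groups $2O$ and $2I$ do not occur.** Each of them has two nonconjugate embeddings in $\mathrm{SU}(2)$. Take $\tilde G$ to be the image of $\rho$. Then $n\le60$ and $h\ge4$, contrary to Proposition 3.5.

**4.2. There is only one base point.** Otherwise there are nonconjugate $\rho_1,\rho_2$, both with image $2T$. Let $\tilde G\subset2T\times2T$ be the image of $(\rho_1,\rho_2)$. By Goursat's lemma, the kernels of its two projections are normal subgroups of $2T$ of equal order. This order is $1$, $2$, $8$ or $24$.

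Order $1$ is impossible, since $2T$ has only one irreducible $2$-dimensional representation with trivial determinant.

For order $2$ we have $n=24$ and $h\ge4$, contrary to Proposition 3.5.

In the remaining cases $Q_8\times Q_8\subset\tilde G$ and $n\le288$. The spin representation $\sigma=\rho_1\otimes S^2\rho_2$ is self-dual of dimension $6$. Its restriction to $Q_8\times Q_8$ is a sum of three distinct irreducible representations, which $\tilde G$ permutes transitively. So $\sigma$ is irreducible. By (2) and (3), $h\ge2+2+6$. Then $n<40(h-2)$, again a contradiction.

**4.3. The base point is reduced.** Let $x$ be the base point and $E=E_\rho$. We claim that $H^1(\operatorname{ad}E)=0$.

For $Q_8$, the bundle $\operatorname{ad}E$ is a sum of three line bundles of order $2$. The three corresponding double coverings are regular by Proposition 2.4.

For $2T$, take $\tilde G=2T$, so that $n=12$. The representation $\operatorname{ad}\rho$ is irreducible of dimension $3$, so $H^1(\operatorname{ad}E)\ne0$ would give $q(Y)\ge3$. By Theorem 1.4 there would be an equivariant fibration with $b\ge3$, contrary to Lemma 3.2. This proves the claim.

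By duality $H^1(S^2E)=0$. The symmetric square of (1) is
$$0\to E\to S^2E\to\mathcal I_x^2(2K)\to0,$$
so $h^1(\mathcal I_x^2(2K))\le h^2(E)=1$. Thus the image of $H^0(2K)\to\mathcal O_x/m_x^2$ has codimension at most $1$, and it equals $m_x/m_x^2$. Hence the base ideal is $m_x$. Bertini's theorem gives the last assertion of Theorem 0.1. That both cases occur is shown in Section 5, Q.E.D.

**4.4.** *Proof of Theorem 0.2.* If $E$ is special, then $\operatorname{ad}E$ is the complexification of a flat $\mathrm{SO}(3)$-bundle whose class $w_2$ is $c_1(E)\bmod2=w_2(S)$.

Conversely, a flat $\mathrm{SO}(3)$-bundle with this class is the adjoint bundle of a $\mathrm U(2)$-bundle $E$ with determinant $K$. The flat connection and a Chern connection on $K$ define a projectively flat connection on $E$ with curvature of type $(1,1)$. So $E$ is special, and the given homomorphism is the projectivization of some $\rho$. Now apply 2.3, 4.1 and 4.2, Q.E.D.

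**4.5.** *Proof of Corollary 0.3.* Let $\eta$ be a character of order $2$. By uniqueness $\rho\otimes\eta\simeq\rho$, so $\eta$ occurs in $S^2\rho$.

For $2T$ there is no such $\eta$. Since $2T$ has a character of order $3$, we get the second alternative.

For $Q_8$ there are exactly three such $\eta$, and it remains to exclude a character $\tau$ of order $4$. As $\tau^2$ occurs in $S^2\rho$, the representation $\sigma=\rho\otimes\tau$ preserves a nondegenerate quadratic form. So $h^0(E_\sigma)=h^2(E_\sigma)\ge1$, and $E_\sigma$ has a quadratic form with values in $K$. Since $p_g=0$, a nonzero section is isotropic. It gives a rational section of the étale double covering of $S$ formed by the isotropic lines. But this covering is connected, because $\sigma$ is irreducible, Q.E.D.

*Remark.* By Theorem 0.2, the existence of a base point depends only on the homotopy type of $S$. So the surfaces with a base point form a union of connected components of the moduli space.

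## 5. A surface with a base point

The bicanonical system is free on Burniat surfaces with $K^2=4$ (see [MP, §§3, 6]). We now construct a surface for which it is not. The following lemma, probably well known, spares us a search for singular points.

**Lemma 5.1.** *A normal projective surface $T$ with $H^2(\mathcal O_T)=0$ has at most one nonrational singular point.*

*Proof.* Let $\nu\colon\tilde T\to T$ be a resolution. By the Leray spectral sequence, $p_g(\tilde T)=0$ and the map
$$H^1(\mathcal O_{\tilde T})\to\bigoplus_P(R^1\nu_*\mathcal O)_P$$
is onto. We may assume that $q(\tilde T)>0$. Then the Albanese image is a smooth curve $B$, and $H^1(\mathcal O_{\tilde T})=H^1(\mathcal O_B)$.

If $P$ is not rational, some exceptional curve over $P$ dominates $B$, since otherwise the map to the $P$-summand would be zero. Hence the map to this summand is injective. By surjectivity the other summands vanish, Q.E.D.

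**5.2. A pencil of quartics.** Let $\mathbb P\to\mathbb P^1$ be the $\mathbb P^2$-bundle with coordinates $w_0,w_1$ of bidegree $(1,0)$, $u_0,u_1$ of bidegree $(3,1)$, and $t$ of bidegree $(0,1)$. Put
$$q_1=2w_0w_1,\quad q_2=w_0^2-w_1^2,\quad q_3=i(w_0^2+w_1^2),\quad\Delta=q_1q_2q_3,$$
$$\ell_0=i(w_0u_0-w_1u_1),\quad \ell_1=w_0u_0+w_1u_1,\quad \ell_2=w_0u_1-w_1u_0,\quad \ell_3=i(w_0u_1+w_1u_0).$$
Then $\sum q_k^2=0$. For fixed $w$, the vector $\ell$ runs through the solutions of
$$q_1\ell_1+q_2\ell_2+q_3\ell_3=0,\qquad q_1\ell_0+q_3\ell_2-q_2\ell_3=0\tag{5}$$
and of their cyclic permutations in the indices $1,2,3$. So this permutation defines an automorphism $c$ of $\mathbb P$.

A second automorphism is $v\colon(w_0,w_1,u_0,u_1)\mapsto(iw_0,-iw_1,-iu_1,-iu_0)$. It sends $(q;\ell)$ to $(q_1,-q_2,-q_3;\ell_3,\ell_2,\ell_1,\ell_0)$. Together $c$ and $v$ generate a group $A_4$, which is transitive on the six roots of $\Delta$. Let $V\subset A_4$ be the Klein subgroup.

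Put $a_1=q_1q_2t$, $a_2=q_2q_3t$, $a_3=q_3q_1t$, and
$$M=\begin{pmatrix}\ell_0&a_1&a_2&a_3\\a_1&\ell_1&a_3&a_2\\a_2&a_3&\ell_2&a_1\\a_3&a_2&a_1&\ell_3\end{pmatrix}.$$
Both $c$ and $v$ transform $M$ into $JMJ^{t}$, with $J$ a signed permutation matrix. For $v$ one has $Jy=(y_3,-y_2,y_1,-y_0)$, so $J^2=-1$.

Let $Z\subset\mathbb P$ be the surface $\det M=0$, and let $Y'$ be its normalization. Explicitly,
$$\det M=\ell_0\ell_1\ell_2\ell_3-\sum_{\rm cyc}a_1^2(\ell_0\ell_1+\ell_2\ell_3)+2a_1a_2a_3\sum_j\ell_j+\sum_k a_k^4-2\sum_{j<k}a_j^2a_k^2.\tag{6}$$

**5.3. The fibres.** Put $N=\frac i2(u_0^2+u_1^2)$ and $Q=q_3u_0u_1-a_2^2$. Then
$$\ell_0\ell_2-a_2^2=Q-q_1N,\qquad\ell_1\ell_3-a_2^2=Q+q_1N.$$
Hence (6) has the form $Q^2-q_1^2\Theta$, and at $w=(1,0)$
$$Q=iu_0u_1+t^2,\qquad\Theta=N^2+2Nt^2+2(1+i)(u_0+u_1)t^3.$$

On the conic $Q=0$ put $t=1$ and $u_0+u_1=(1+i)m$. Then $N=1-m^2$ and
$$\Theta=(m^2-1)^2-2(m-i)^2.$$
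This quartic has four distinct roots. None of them satisfies $m^2=2$, which is the condition $u_0=u_1$. So $\Theta$ has eight simple zeros on the conic.

It follows that near this fibre $Y'$ is given by $Q=q_1\zeta$, $\zeta^2=\Theta$, and that the fibre is a smooth connected curve of genus $3$. In the chart $w_0=1$, the involution $v$ acts by
$$(w_1,u_0,u_1,\zeta)\mapsto(-w_1,u_1,u_0,-\zeta).$$
It has no fixed point on the fibre, since $\Theta\ne0$ where $u_0=u_1$. Each involution in $V$ fixes only two points of $\mathbb P^1$, and these are roots of $\Delta$. By symmetry, *$V$ acts freely on $Y'$.*

Over $\Delta\ne0$ the forms $\ell_j$ are pairwise independent. So each fibre of $Z$ there meets the line $t=0$ in four distinct points, and is reduced. The general fibre has geometric genus $3$, so it is a smooth quartic. Thus $Z$ is normal over $\Delta\ne0$.

The divisor $t=0$ also meets each of the six special fibres of $Y'$ in four distinct points. So it consists of four disjoint sections $\Gamma_j=\{t=\ell_j=0\}$, and $Y'$ is smooth along $\Delta t=0$.

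By adjunction $\omega_Z=\mathcal O(8,1)$, and the conductor on $Y'$ is the divisor $\Delta=0$. Therefore $K_{Y'}\sim2F+\sum\Gamma_j$, where $F$ is a fibre.

**5.4. A double covering.** On $Z$ the cofactors of $M$ satisfy $m_{jj}m_{kk}=m_{jk}^2$. Let $\tilde Y\to Y'$ be the normal double covering obtained by adjoining $y_0,\dots,y_3$ of bidegree $(3,0)$ with
$$y_jy_k=m_{jk}/(\Delta t^3).$$
We determine its branch divisor.

- At a smooth point of $Z$ with $\Delta t\ne0$, some $m_{jj}$ is nonzero, so the covering is étale there.
- On the special fibre of 5.3, $m_{00}/q_1=\ell_2(\zeta+N)$ is not identically zero. So this fibre is not in the branch divisor, and by symmetry neither are the other five.
- Along $\Gamma_j$ the cofactor $m_{jj}$ is generically nonzero, so the covering is branched there.

Let $e_j\subset\tilde Y$ be the reduced preimage of $\Gamma_j$. Then $K_{\tilde Y}\sim2F+3\sum e_j$ is Cartier, and adjunction gives $e_j^2=-1$. Contract the $e_j$. We obtain a normal Gorenstein surface $Y$ with
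$$K_Y=2L,\qquad L^2=4,$$
where $L$ is the image of $F$. The pencil spanned by $w_0,w_1$ in $|L|$ has four simple base points. In particular $L$ is nef.

The rule $y\mapsto Jy$ lifts $c$ and $v$ to $\tilde Y$. The square of the lift of $v$ changes the signs of $w,u,y$, so it is the identity. Therefore the group of all lifts is $A_4\times\mathbb Z_2$ and not $2T$. Thus $A_4$ acts on $Y$. The subgroup $V$ acts freely and permutes the four base points.

The bundle $L$ is $2T$-linearized, and the isomorphism $K_Y\simeq2L$ is $A_4$-equivariant up to a character. Hence it is $V$-equivariant.

**Lemma 5.5.** *$H^0(K_Y)=\langle q_1,q_2,q_3\rangle$.*

*Proof.* We have $H^0(K_Y)=H^0(\tilde Y,2F+2\sum e_j)$. We split this space under the covering involution.

On a general fibre $C$ of $Z$, write $\operatorname{div}m_{00}=2D$. An anti-invariant section restricts to a section of $\mathcal O_C(D)(-1)$. This sheaf is the cokernel of $M\colon\mathcal O_{\mathbb P^2}(-2)^4\to\mathcal O_{\mathbb P^2}(-1)^4$ (Hesse; see [Be, §4]), so it has no sections.

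An invariant section has the form $\alpha t+\beta_0u_0+\beta_1u_1$, with coefficients rational in $w$ and homogeneous of degrees $2,-1,-1$. Every fibre of $Z$ spans its plane, so these coefficients have no poles. Hence $\beta_0=\beta_1=0$ and $\alpha$ is a quadratic form, Q.E.D.

**5.6.** *End of the proof of Theorem 0.1.* The quotient $T=Y/V$ is normal and Gorenstein, with $K_T$ nef and $K_T^2=4$. The group $V$ has no invariants in $\langle q_1,q_2,q_3\rangle$. Hence $H^0(K_T)=0$ and $H^2(\mathcal O_T)=0$.

By Lemma 5.1, a nonrational singular point of $T$ would be fixed by $c$. All elements of $cV$ are conjugate to $c$, so $c$ would fix a singular point of $Y$. It would then fix a singular point of $Z$ with $\Delta t\ne0$.

At such a point we may take $t=1$ and $q=(1,\omega,\omega^2)$, with $\omega$ a primitive cube root of unity. Then $cq=\lambda q$ for a primitive cube root $\lambda$, and the point is fixed only if $c\ell=\lambda^2\ell$. The solutions of (5) are spanned by
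$$(0,1,\omega,\omega^2)\qquad\text{and}\qquad(\omega-\omega^2,1,1,1),$$
with eigenvalues $\lambda$ and $1$. So $\ell=0$. By (6), the derivative of $\det M$ at this point along the second vector is $2a_1a_2a_3(3+\omega-\omega^2)\ne0$. So $Z$ is not singular there.

Thus $T$ has only Du Val singularities. Its minimal resolution $S$ is a minimal surface of general type with $K_S^2=4$ and $p_g=0$.

Finally, the bundle $L\otimes\langle w_0,w_1\rangle^*$ is $V$-linearized. It descends to a rank $2$ bundle on $T$ with determinant $K_T$. Its tautological section vanishes at one reduced smooth point $x$, the image of the four base points of the pencil. This gives a nonsplit extension (1) on $S$. Hence $x$ is a base point of $|2K_S|$, Q.E.D.
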